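\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{{\mathbb{H}}^{n}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tu}{\widetilde u}
\newcommand{\tv}{\widetilde v}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Fractional Lane--Emden systems]{A Liouville theorem for fractional Lane--Emden systems in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal P_\gamma$ be the CR covariant operator of order $2\gamma<Q$ in the Heisenberg group $\CH$. We prove that the system $\mathcal P_\gamma u=v^p$, $\mathcal P_\gamma v=u^q$ has no positive solution below the critical hyperbola, as long as $p,q\le\frac{Q+2\gamma}{Q-2\gamma}+\varepsilon_0$ for some $\varepsilon_0(n,\gamma)>0$. No symmetry, boundedness or finite energy is assumed. Thus the Lane--Emden conjecture in $\CH$ holds near the diagonal, with the exact threshold, in every dimension and for every order. The result is stable under perturbations of the operator. The proof combines a plurisubharmonic extension to the Siegel domain with a localized Pohozaev identity.
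\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper is concerned with the nonexistence of positive solutions of the system
\begin{equation}\label{P}
\mathcal P_\gamma u=v^p,\qquad \mathcal P_\gamma v=u^q\qquad\mbox{in }\CH,
\end{equation}
where $p,q>0$, $0<2\gamma<Q=2n+2$, and $\mathcal P_\gamma$ is the CR covariant operator of order $2\gamma$. In particular, $\mathcal P_1$ is a multiple of $-\Delta_\bH$. The inverse $K_\gamma$ of $\mathcal P_\gamma$ is the convolution with a positive multiple of $|\xi|^{2\gamma-Q}$, where $|\xi|$ is the gauge norm (see \cite{BFM,FL}). By a positive solution of \eqref{P} we mean a pair of positive continuous functions such that $u=K_\gamma v^p$ and $v=K_\gamma u^q$.

For $0<\gamma<1$, Frank, Gonz\'alez, Monticelli and Tan \cite{FGMT} realized $\mathcal P_\gamma$ as a Dirichlet-to-Neumann map. When $\gamma=\frac12$, the corresponding operator in $\CH\times\R^+$ is
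$$\mathcal L=\Delta_\bH+\partial_\lambda^2+4\lambda^2\partial_t^2 .$$
Our starting point is the following theorem of Cinti and Tan for a single equation.

\begin{Thm}[Theorem 1.4 in \cite{CT}]\label{thm-CT}
Let $0<p<\frac{Q+1}{Q-1}$. If $U\in C^2(\CH\times\R^+)\cap C^1(\overline{\CH\times\R^+})$ is nonnegative, satisfies $\mathcal LU=0$ with $-\partial_\lambda U=U^p$ on $\{\lambda=0\}$, and has the cylindrical form $U(|z|,t,\lambda)$, then $U\equiv0$.
\end{Thm}

The symmetry assumption comes from the moving plane method of Birindelli and Prajapat \cite{BP}, whose reflection does not fix the plane pointwise. For the system, the expected statement is the Lane--Emden conjecture in $\CH$: there is no positive solution, symmetric or not, when
\begin{equation}\label{sub}
\frac1{p+1}+\frac1{q+1}>\frac{Q-2\gamma}{Q}.
\end{equation}
The inequality has to be strict, because on the critical hyperbola the system is solved by the extremals of the Hardy--Littlewood--Sobolev inequality \cite{FL,Han}. The hyperbola meets the diagonal at
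$$p_*=\frac{Q+2\gamma}{Q-2\gamma}.$$
Our main result is the following.

\begin{Thm}\label{main}
Let $n\ge1$ and $0<2\gamma<Q$. There is $\varepsilon_0=\varepsilon_0(n,\gamma)>0$ such that \eqref{P} has no positive solution whenever \eqref{sub} holds and
\begin{equation}\label{box}
\max\{p,q\}\le p_*+\varepsilon_0 .
\end{equation}
\end{Thm}

The theorem covers the whole square $0<p,q\le p_*$ except its critical corner. Since \eqref{sub} implies $\min\{p,q\}<p_*$, it also proves the conjecture, up to the exact hyperbola, for $|p-q|\le\varepsilon_0$. We do not prove the conjecture for all exponents. The number $\varepsilon_0$ comes from a compactness argument and is not explicit.

For the two local problems, Theorem \ref{main} takes the following form. The special case $p=q$, $U=V$ of part (i) is Theorem \ref{thm-CT} without the symmetry assumption.

\begin{Thm}\label{main2}
Let $p,q>0$ satisfy \eqref{sub} and \eqref{box}.

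{\rm(i)} Let $\gamma=\frac12$. If $U,V\in C^2(\CH\times\R^+)\cap C^1(\overline{\CH\times\R^+})$ are nonnegative and
$$
\begin{cases}
\mathcal LU=\mathcal LV=0&\mbox{in }\CH\times\R^+,\\
-\partial_\lambda U=V^p,\quad-\partial_\lambda V=U^q&\mbox{on }\CH\times\{\lambda=0\},
\end{cases}
$$
then $U\equiv V\equiv0$.

{\rm(ii)} Let $\gamma=1$. If $u,v\in C^2(\CH)$ are nonnegative, $-\Delta_\bH u=v^p$ and $-\Delta_\bH v=u^q$, then $u\equiv v\equiv0$.
\end{Thm}

The result persists for nearby operators which are not CR covariant. We call \emph{kernel} a smooth function $k:\CH\setminus\{0\}\to(0,\infty)$ with $k(\xi^{-1})=k(\xi)$ which is homogeneous of degree $-\nu$ for some $0<\nu<Q$. We consider
\begin{equation}\label{I}
u=Kv^p,\quad v=Ku^q,\qquad Kf(\xi)=\int_{\CH}k(\eta^{-1}\circ\xi)f(\eta)\,d\eta .
\end{equation}

\begin{Thm}\label{main3}
Let $n\ge1$ and $0<2\gamma<Q$. There is $\varepsilon_0>0$ such that \eqref{I} has no positive continuous solution if \eqref{box} holds and
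$$|\nu-(Q-2\gamma)|+\|k-1\|_{C^1(\{|\xi|=1\})}\le\varepsilon_0,\qquad\frac1{p+1}+\frac1{q+1}>\frac\nu Q .$$
\end{Thm}

This applies to the pure fractional powers studied in \cite{FF}. If $h_\tau$ is the heat kernel, then $(-\Delta_\bH)^{-\sigma}$ has the kernel $\Gamma(\sigma)^{-1}\int_0^\infty\tau^{\sigma-1}h_\tau\,d\tau$ (see \cite{Fo}). It depends continuously on $\sigma$ in $C^1(\{|\xi|=1\})$, and it is a multiple of $|\xi|^{2-Q}$ for $\sigma=1$. Hence, for $\sigma$ close to $1$, the equation $u=(-\Delta_\bH)^{-\sigma}u^p$ has no positive continuous solution in the full range $0<p<\frac{Q+2\sigma}{Q-2\sigma}$.

In $\R^n$, the scalar Liouville theorem is due to Gidas and Spruck \cite{GS}, and de Figueiredo and Felmer \cite{dFF} treated the system in the square by moving planes. The Euclidean Lane--Emden conjecture was proved recently in \cite{OAI}, and its fractional version in \cite{LLZ}.

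In $\CH$, the scalar equation of order two is well understood. Ma and Ou \cite{MO} proved nonexistence in the subcritical range, and the classification of Jerison and Lee \cite{JL} at the critical exponent holds without finite energy \cite{Li}. Results without symmetry for the scalar integral equation are stated in \cite{PV}. We do not use them; see the remark after Theorem 1.2 in \cite{LZ} on their reflection argument.

For the system with $\gamma=1$, cylindrical solutions with $1<p,q<p_*$ are excluded in \cite{KRZ}, and solutions with Hopf circle symmetry are treated in \cite{Hopf}. Without symmetry, Wang and Zhang \cite{WZ} prove the conjecture when $2(\max\{p,q\}+1)\ge(Q-3)(pq-1)$, which settles the case $n=1$. For $n\ge2$ and $p,q\ge1$, Zhang, Chen, Wang and Zhong \cite{ZCWZ} prove it when the two sides of \eqref{sub} differ by at least an explicit amount, which exceeds $\frac1{2Q^2}$. These two results include pairs far from the diagonal, which we do not treat, but for $n\ge2$ both stay at a positive distance from $(p_*,p_*)$.

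We now describe the proof. The first tool is an extension of the solution to the Siegel domain with plurisubharmonic logarithm. This idea is due to Liao and Zhou \cite{LZ} and to Xu and Yang \cite{XY}, who used it to prove the symmetry of singular solutions of the scalar equation with $\gamma=1$. From them we also take the commutation with complex Hessians and the comparison of a Hessian with a supersolution. Here we construct the extension for every order and for systems, and we maximize a quotient of two second derivatives. For $p,q\le p_*$, this shows that a bounded solution exists only at the corner, and that some of its translates then converge to a pair of bubbles.

The second tool allows us to leave the square. A solution with exponents near the corner must contain an almost isolated bubble. In a Pohozaev identity around this bubble, the subcritical term and the interaction with the rest of the solution have the same sign, which is impossible. This is a variant of the sign argument for isolated blow-up points (see \cite{JLX}). We write the identity with an interaction measure and a horizontally corrected dilation, as in \cite{WZ}.

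The plan of the paper is the following:
\begin{itemize}
\item Section 2 contains the notation and some elementary estimates;
\item Section 3 constructs the plurisubharmonic extension;
\item Section 4 proves the maximum principle and the Pohozaev estimate;
\item Section 5 deduces Theorems \ref{main}, \ref{main2} and \ref{main3}.
\end{itemize}

\section{Preliminary facts on the Heisenberg group}

We write $\xi=(z,t)$, with $z=x+iy\in\C^n$, and
$$\hat\xi\circ\xi=(\hat z+z,\ \hat t+t+2\im(\hat z\cdot\bar z)),\qquad\delta_\ell\xi=(\ell z,\ell^2t).$$
The gauge $|\xi|=(|z|^4+t^2)^{1/4}$ defines the distance $d(\xi,\eta)=|\eta^{-1}\circ\xi|$, with balls $B(\xi,R)$ and $B_R=B(0,R)$. As usual $X_j=\partial_{x_j}+2y_j\partial_t$, $Y_j=\partial_{y_j}-2x_j\partial_t$, $\nabla_\bH=(X_1,\dots,Y_n)$ and $\Delta_\bH=\sum_j(X_j^2+Y_j^2)$.

In the next three lemmas $k$ is any kernel and $2\gamma=Q-\nu$. A \emph{solution} is a pair of positive continuous functions satisfying \eqref{I}. We say that the \emph{data} $(k_j,p_j,q_j)$ converge if $k_j$ tends to a kernel $k$ in $C^1(\partial B_1)$, $\nu_j\to\nu$, and $p_j,q_j$ have finite limits.

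Solutions are smooth. Indeed, the dyadic piece of $k$ at scale $2^{-i}$ has $L^1$ norm $O(2^{-2\gamma i})$, and a Euclidean derivative of it costs a factor $O(4^i)$. So $K$ improves local H\"older regularity by any amount less than $\min\{1,\gamma\}$, and one can iterate.

\begin{Lem}\label{mass}
If $(u,v)$ is a solution, then $pq\ge1+2\gamma/\nu$. The numbers $\sigma_1=\frac{2\gamma(p+1)}{pq-1}$ and $\sigma_2=\frac{2\gamma(q+1)}{pq-1}$ do not exceed $\nu$, and
$$\int_{B(\xi,R)}v^p\le CR^{\nu-\sigma_1},\qquad\int_{B(\xi,R)}u^q\le CR^{\nu-\sigma_2}$$
for all $\xi$ and $R$. The constant is uniform along convergent data.
\end{Lem}

\begin{proof}
The infima $\underline u,\underline v$ on $B(\xi,R)$ satisfy
$$\underline u\ge cR^{-\nu}\int_{B(\xi,R)}v^p\ge cR^{2\gamma}\underline v^p,\qquad\underline v\ge cR^{-\nu}\int_{B(\xi,R)}u^q\ge cR^{2\gamma}\underline u^q .$$
Thus $\underline u^{1-pq}\ge cR^{2\gamma(p+1)}$. Since $\underline u\le u(\xi)$, letting $R\to\infty$ gives $pq>1$. Then $\underline u\le CR^{-\sigma_1}$ and likewise $\underline v\le CR^{-\sigma_2}$, which proves the integral bounds. These force $\sigma_i\le\nu$, hence $pq-1\ge2\gamma/\nu$, and this makes the constants uniform.
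\end{proof}

In particular $pq\ne1$, so a constant factor in $k$ can be absorbed by multiplying $u$ and $v$ by constants. Also, neither $u$ nor $v$ is constant.

\begin{Lem}\label{compact}
{\rm(i)} Let $(u_j,v_j)$ be solutions for convergent data. Suppose that $u_j,v_j\le1$ on balls exhausting $\CH$ and that $u_j(0)+v_j(0)\ge c>0$. Then a subsequence converges locally uniformly to a solution for the limit data.

{\rm(ii)} If \eqref{I} has a solution, then it has one with $u,v\le1$ and $u(0)+v(0)\ge4^{-Q}$.
\end{Lem}

\begin{proof}
(i) On a fixed compact set, the contribution of $B_R$ to the integrals in \eqref{I} is equicontinuous. By Lemma \ref{mass}, the contribution of $\CH\setminus B_R$ tends to zero as $R\to\infty$, uniformly in $j$. Hence a subsequence converges and the limit satisfies \eqref{I}. It is not zero, so both components are positive.

(ii) We use the doubling argument of \cite{PQS}. Let $M=u^{1/\sigma_1}+v^{1/\sigma_2}$. For each $j$ there is $\xi_j$ with $M\le2M(\xi_j)$ on $B(\xi_j,j/M(\xi_j))$; otherwise we could construct a Cauchy sequence along which $M$ doubles at each step. Put $\ell_j=1/(2M(\xi_j))$ and apply (i) to $\ell_j^{\sigma_1}u(\xi_j\circ\delta_{\ell_j}\xi)$ and $\ell_j^{\sigma_2}v(\xi_j\circ\delta_{\ell_j}\xi)$.
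\end{proof}

\begin{Lem}\label{harnack}
If $(u,v)$ is a bounded solution, then $\sup_{B(\xi,1)}v^p\le Cu(\xi)$ and $\sup_{B(\xi,1)}u^q\le Cv(\xi)$ for all $\xi$.
\end{Lem}

\begin{proof}
Let $\bar u(\xi)=\int(1+d(\xi,\eta))^{-\nu}v^p(\eta)\,d\eta$, and define $\bar v$ in the same way from $u^q$. Then $\bar u\le Cu$ and $\bar u(\eta)\le(1+d(\xi,\eta))^\nu\bar u(\xi)$, and the same holds for $\bar v$. Consequently $\bar u(\xi)\ge c\int_{B(\xi,1)}v^p\ge c\,\bar v(\xi)^p$. For $r\le1$,
$$u(\xi)\le C_r\bar u(\xi)+Cr^{2\gamma}\sup_{B(\xi,r)}v^p,\qquad v(\xi)\le C_r\bar v(\xi)+Cr^{2\gamma}\sup_{B(\xi,r)}u^q .$$
Since $u^{pq}\le Cu$, for small $r$ the bounded function $w=u+v^p$ satisfies $w(\xi)\le C\bar u(\xi)+\frac12\sup_{B(\xi,1)}w$. By iteration, $w\le C\sum_j2^{-j}(1+j)^\nu\,\bar u$. This gives the first estimate, and the second is symmetric.
\end{proof}

We shall describe the Siegel domain in homogeneous coordinates. For $Z=(Z_0,Z',Z_{n+1})$ and $W$ in $\C\times\C^n\times\C$, let
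$$\ip ZW=\tfrac12(Z_{n+1}\overline{W_0}+Z_0\overline{W_{n+1}})-Z'\cdot\overline{W'},\qquad\mathcal C=\{Z:\ip ZZ>0\}.$$
This form has signature $(1,n+1)$, so it is negative definite on $Z^\perp$ for $Z\in\mathcal C$. A function $F$ on $\mathcal C$ has \emph{degree} $b$ if $F(cZ)=|c|^{-2b}F(Z)$ for all $c\in\C\setminus\{0\}$. We identify it with its restriction to either of two slices. The first is the \emph{half-space}
$$Z(\xi,s)=(1,z,|z|^2+s-it),\qquad\xi\in\CH,\ s>0,$$
where $\ip ZZ=s$. If $\eta^{-1}\circ\xi=(\hat z,\hat t)$, then
\begin{equation}\label{pairing}
2\ip{Z(\xi,s)}{Z(\eta,0)}=|\hat z|^2+s-i\hat t .
\end{equation}
The second is the \emph{ball} $e_0+\sum_{i=1}^{n+1}y_ie_i$, $y\in\bB=\{|y|<1\}\subset\C^{n+1}$, where $\ip ZZ=1-|y|^2$. Here $e_0=(1,0,1)=Z(0,1)$, $e_{n+1}=(1,0,-1)$, and $e_1,\dots,e_n$ is the standard basis of the middle factor. We also fix the null vector $e=(0,0,2)$, for which $\ip Ze=Z_0$.

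The group $\mathcal G$ of linear maps preserving the form is transitive on $\{\ip ZZ=1\}$. It contains the translations $Z(\xi,s)\mapsto Z(\eta\circ\xi,s)$, which fix $e$, and the dilations $Z(\xi,s)\mapsto\ell^{-1}Z(\delta_\ell\xi,\ell^2s)$. For $a\in\C^{n+2}$ we put
$$\partial_a=\sum_ia_i\frac{\partial}{\partial Z_i},\qquad H_a=\partial_a\overline{\partial_a},\qquad\Box=H_{e_0}-\sum_{i=1}^{n+1}H_{e_i}.$$
The operators $H_a$ and $\Box$ raise the degree by one, and $\Box$ commutes with $\mathcal G$. On the half-space, $\partial_e=\partial_s+i\partial_t$. On the ball, for functions of degree $b$, $\Box$ is the elliptic operator
\begin{equation}\label{boxball}
\Box=(y\cdot\partial_y+b)(\bar y\cdot\partial_{\bar y}+b)-\sum_i\partial_{y_i}\partial_{\bar y_i}.
\end{equation}

\section{Plurisubharmonic extension}

We set
$$\alpha=\frac{Q-2\gamma}4,\qquad\beta=\frac{Q+2\gamma}4,$$
so that $\beta-\alpha=\gamma$, $\beta+\alpha=n+1$ and $\beta=p_*\alpha$.

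\begin{Def}
For $b>0$, $\cS_b$ is the set of positive continuous functions $F$ of degree $b$ such that, as distributions, $\Box F\ge0$ and $H_aF\ge0$ for all $a\in\C^{n+2}$.
\end{Def}

Given $F\in\cS_b$, let $\phi=\log F$, define the vector $\zeta$ by $\partial_a\phi=-\ip a\zeta$, and put
$$\tau=-\Box\phi,\qquad g=-\ip{\zeta-be}{\zeta-be}.$$
We use $g$ only on the half-space.

\begin{Lem}\label{pointwise}
Let $F\in\cS_b$. On compact subsets of $\mathcal C$, the gradient and the complex Hessian of $\phi$ are bounded independently of $F$. Almost everywhere on the half-space we have $H_a\phi\ge0$, $g\ge0$, and
\begin{gather}
H_aF=F\big(H_a\phi+|\ip a\zeta|^2\big),\qquad\Box F=F\big(\ip\zeta\zeta-\tau\big),\label{chain}\\
0\le\tau\le\ip\zeta\zeta\le\frac{b^2}s,\qquad\ip\zeta\zeta+g=2b\re\ip e\zeta=-2b\,\partial_s\phi,\label{tau}\\
0\le H_eF\le-\frac{2b}s\,\partial_sF.\label{He}
\end{gather}
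\end{Lem}

\begin{proof}
Suppose first that $F$ is smooth. Then \eqref{chain} is the chain rule. By homogeneity, at the point $Z$ we have $\ip Z\zeta=b$ and $H_{a+cZ}\phi=H_a\phi$. Choosing $c$ so that $\ip{a+cZ}\zeta=0$, we obtain $H_a\phi\ge0$ from \eqref{chain}. The number $\tau$ is the trace of this nonnegative form on $Z^\perp$, and $\tau\le\ip\zeta\zeta$ because $\Box F\ge0$. Writing $\zeta=bZ/\ip ZZ+\zeta^\perp$, we get
$$\tau-\ip{\zeta^\perp}{\zeta^\perp}\le b^2/\ip ZZ,\qquad\ip\zeta\zeta\le b^2/\ip ZZ .$$
This proves the uniform bounds and the first part of \eqref{tau}.

On the half-space $\zeta-be\in Z^\perp$, so $g\ge0$. Expanding $g$ gives the second part of \eqref{tau}. The vector $e^\perp=e-Z/s$ lies in $Z^\perp$ and $\ip{e^\perp}{e^\perp}=-1/s$. Hence $H_e\phi\le\tau/s$ and $|\ip e\zeta|^2=|\ip{e^\perp}{\zeta-be}|^2\le g/s$, and \eqref{He} follows.

A general $F$ is a locally uniform limit of smooth elements of $\cS_b$, obtained by convolution over $\mathcal G$. The uniform bounds pass to the limit. So $\phi$ has locally bounded Laplacian, it belongs to $W^{2,m}_{\rm loc}$ for all $m<\infty$, and the computation is valid almost everywhere.
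\end{proof}

We record some consequences. The elements of $\cS_b$ satisfy a uniform Harnack inequality on compact sets, and $\nabla\phi$ is uniformly bounded in $C^{1/2}_{\rm loc}$. A sequence in $\cS_b$ which stays between two positive constants at one point has a subsequence converging locally uniformly to an element of $\cS_b$. Every $F\in\cS_b$ is nonincreasing in $s$. If $\tau\equiv0$, then $\phi$ is pluriharmonic. If $g\equiv0$, then $\zeta=be$ and $F$ is constant on the half-space; by \eqref{tau}, this happens whenever $\ip e\zeta\equiv0$.

For $F$ of degree $\alpha$, the symbol $F^p$ will denote the function of degree $\beta$ which equals the $p$-th power of $F$ on the half-space. For $\kappa\ge0$ we set
$$D_\kappa=\kappa\Box-H_e .$$
The next lemma is the reason for the restriction $p,q\le p_*$.

\begin{Lem}\label{power}
If $F\in\cS_\alpha$ and $0<p\le p_*$, then $F^p\in\cS_\beta$, and on the half-space
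\begin{equation}\label{key}
D_\kappa F^p\ge pp_*F^{p-1}D_\kappa F+\kappa pF^p\big((p_*-1)\tau+(p_*-p)g\big).
\end{equation}
\end{Lem}

\begin{proof}
Let $S=F^p$. Then $\log S=p\phi-\alpha(p_*-p)\log|Z_0|^2$ is plurisubharmonic, and so is $S$. On the half-space, the vector associated with $S$ is $p\zeta+\alpha(p_*-p)e$. By the chain rule and \eqref{tau},
\begin{align*}
\frac{\Box S}S&=p^2\ip\zeta\zeta+p(p_*-p)\big(\ip\zeta\zeta+g\big)-p\tau\\
&=pp_*\frac{\Box F}F+p(p_*-1)\tau+p(p_*-p)g\ge0 .
\end{align*}
Finally $H_eS/S=pH_e\phi+p^2|\ip e\zeta|^2\le pp_*H_eF/F$, because $p_*\ge\max\{1,p\}$.
\end{proof}

We now extend $K_\gamma$ to the half-space. Let $\Phi(r)={}_2F_1(\alpha+1,\alpha+1;2;1-r)$, which is comparable to $r^{-2\alpha}$ on $(0,1]$. Let $\mu$ be the positive measure on $[0,1]$ with density $c_0\alpha^2r^n\Phi(r)$ and an atom of mass $c_0$ at $r=1$, where $c_0=\Gamma(\beta)^2/(\Gamma(\gamma)\,n!)$. Termwise integration and Gauss's summation formula give
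\begin{equation}\label{moments}
\begin{gathered}
\mu_j:=\int r^j\,d\mu=c_0\,{}_2F_1(\alpha,\alpha;n+1+j;1)=\frac{(\gamma)_j(n+1)_j}{(\beta)_j^2},\\
\mu_j-\mu_{j+1}=\frac{\alpha^2}{\beta^2}\,\frac{(\gamma)_j(n+1)_j}{(\beta+1)_j^2}.
\end{gathered}
\end{equation}
In particular $\mu$ is a probability measure. For $0\le r<1$ put
$$\cM_rS(Z)=\ip ZZ^\gamma\int S\big(Z+\sqrt{r\ip ZZ}\,\omega\big)\,d\omega,$$
where $d\omega$ is the invariant probability measure on $\{\omega\in Z^\perp:\ip\omega\omega=-1\}$. Let $\cM_1S$ be the limit as $r\uparrow1$. If $S$ is plurisubharmonic, these means increase with $r$. We define
$$GS=\int_{[0,1]}\cM_rS\,d\mu(r),\qquad G'T=\int_{[0,1)}\cM_rT\,(1-r)\,d\mu(r).$$
Both operators commute with $\mathcal G$. We let $G$ act from degree $\beta$ to degree $\alpha$, and $G'$ from degree $\beta+1$ to degree $\alpha+1$. In the ball they read
\begin{equation}\label{kernel}
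\begin{gathered}
G'T(x)=C\int_\bB\frac{\Phi(r(x,y))}{|1-x\cdot\bar y|^{2\alpha+2}}\,T(y)\,(1-|y|^2)\,dy,\\
GS(x)=c_0\cM_1S(x)+(1-|x|^2)\,G'\Big(\frac S{1-|y|^2}\Big)(x),
\end{gathered}
\end{equation}
where $1-r(x,y)=(1-|x|^2)(1-|y|^2)|1-x\cdot\bar y|^{-2}$. For $S$ continuous on $\overline\bB$ we also have
\begin{equation}\label{M1}
\cM_1S(x)=\int_{\partial\bB}|1-x\cdot\bar\omega|^{-2\alpha}S(\omega)\,d\omega .
\end{equation}
Indeed, these formulas hold at $x=0$ and are invariant under $\mathcal G$. For $x$ in a compact set, the quotient in \eqref{kernel} is bounded below, is bounded for $y$ near $\partial\bB$, and has the integrable singularity $|x-y|^{-4\alpha}$.

Finally, with a constant $c_1>0$ fixed in the next proof, let
$$\mathcal Ef(Z)=c_1\int_{\CH}|2\ip Z{Z(\eta,0)}|^{-2\alpha}f(\eta)\,d\eta .$$
We normalize the kernel of $K_\gamma$ to be $c_1|\xi|^{-4\alpha}$. By \eqref{pairing}, $\mathcal Ef(\xi,s)\uparrow K_\gamma f(\xi)$ as $s\downarrow0$ when $f\ge0$.

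\begin{Lem}\label{commute}
Let $S\in\cS_\beta$, and suppose that $S(\xi,s)\uparrow f(\xi)$ as $s\downarrow0$, where $f$ is bounded and continuous and $K_\gamma f<\infty$. Then $c_0\cM_1S=\mathcal Ef$, and
\begin{equation}\label{comm}
H_aGS=G'H_aS\qquad\mbox{for all }a\in\C^{n+2},
\end{equation}
the right-hand side being continuous. Moreover $GS\in\cS_\alpha$ and $\mathcal Ef\le GS\le K_\gamma f$.
\end{Lem}

\begin{proof}
By translation and dilation, it suffices to compute $\cM_1S$ at the center $e_0$ of the ball. Put $w=|z|^2+s-it$. The two slices are related by
$$S(y)=C|1+w|^{2\beta}S(\xi,s),\quad dy=\frac{C\,d\xi\,ds}{|1+w|^{2n+4}},\quad1-|y|^2=\frac{4s}{|1+w|^2}.$$
Hence, with $I_\epsilon(\xi)=\{s:\epsilon<4s|1+w|^{-2}<2\epsilon\}$,
$$\int_{\epsilon<1-|y|^2<2\epsilon}\frac{S(y)\,dy}{1-|y|^2}=C\int_{\CH}\int_{I_\epsilon(\xi)}\frac{S(\xi,s)}{|1+w|^{2\alpha}}\,\frac{ds}s\,d\xi .$$
As $\epsilon\to0$, the left-hand side tends to a fixed multiple of $\cM_1S(e_0)$. Since $|1+w|$ is comparable to $s+1+|\xi|^2$, the $ds/s$ measure of $I_\epsilon(\xi)$ is uniformly bounded. So the inner integral is at most $Cf(\xi)(1+|\xi|)^{-4\alpha}$. For fixed $\xi$ and small $\epsilon$, $I_\epsilon(\xi)$ consists of an interval tending to $0$, whose measure tends to $\log2$, and an interval tending to $\infty$, where the integrand tends to zero. By dominated convergence, $c_0\cM_1S(e_0)=\mathcal Ef(e_0)$ for a suitable $c_1=c_1(n,\gamma)$.

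The limit just found is the mean over $\partial\bB$ of the boundary values of $S$, written in the coordinates $\xi$. Let $S_\rho(y)=S(\rho y)$. By the theorems of Dini and Scheff\'e, $S_\rho$ converges to these boundary values in $L^1(\partial\bB)$ as $\rho\uparrow1$. By \eqref{M1}, $\cM_1S_\rho\to\cM_1S$ locally uniformly.

We turn to \eqref{comm}. For $W\in\mathcal C$ let $\psi_b=|\ip\cdot W|^{-2b}$. At a point with $\ip ZZ=\ip ZW=1$, the binomial series gives
$$\cM_r\psi_b(Z)=\sum_{j\ge0}\frac{(b)_j^2}{j!\,(n+1)_j}\,r^j\big(1-\ip WW\big)^j .$$
By \eqref{moments} and homogeneity,
$$G\psi_\beta=\ip WW^{-\gamma}\psi_\alpha,\qquad G'\psi_{\beta+1}=\frac{\alpha^2}{\beta^2}\ip WW^{-\gamma}\psi_{\alpha+1}.$$
Since $H_a\psi_b=b^2|\ip aW|^2\psi_{b+1}$, the identity \eqref{comm} holds for $\psi_\beta$. Differentiating in $W$ and $\overline W$ at $e_0$, we obtain it for all polynomials in $y,\bar y$. By \eqref{kernel}, \eqref{M1} and density, it holds in the sense of distributions for all functions in $W^{2,m}(\bB)$, with $m$ large. In particular it holds for $S_\rho$.

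We let $\rho\uparrow1$. We have $S_\rho\to S$ in $W^{2,m}_{\rm loc}(\bB)$. At a point $Z$ of the ball, $a\mapsto H_aS_\rho$ is a nonnegative Hermitian form which takes the value $\beta^2S_\rho$ at $a=Z$. Therefore
$$0\le H_aS_\rho(y)\le C_a(S+\Delta S)(\rho y),$$
where $\Delta$ is the Euclidean Laplacian of $\bB$. The subharmonic function $S$ has bounded spherical means, so $S$ and $(1-|y|)\Delta S$ are integrable. Thus the integrals of $S_\rho$ and of $(1-|y|^2)H_aS_\rho$ over a thin neighborhood of $\partial\bB$ are small, uniformly for $\rho$ near $1$. We can now pass to the limit in \eqref{kernel}. This proves \eqref{comm} and the continuity of $GS$ and $G'H_aS$.

Since $\Box$ is a linear combination of the $H_a$, we also have $\Box GS=G'\Box S\ge0$. Hence $GS\in\cS_\alpha$, and $GS$ is nonincreasing in $s$. For $r<1$, $\cM_rS(\xi,s)$ is bounded by both $K_\gamma f(\xi)/c_0$ and $C_rs^\gamma\sup f$. So $GS-\mathcal Ef=\int_{[0,1)}\cM_rS\,d\mu$ is nonnegative and tends to zero as $s\downarrow0$. It follows that $GS\le K_\gamma f$.
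\end{proof}

\begin{Prop}\label{extension}
Let $(u,v)$ be a bounded positive solution of \eqref{P} with $p,q\le p_*$. There are $\tu,\tv\in\cS_\alpha$ with $\tu=G\tv^p$ and $\tv=G\tu^q$, and constants $\epsilon,\theta\in(0,1)$ and $C$, such that
\begin{equation}\label{ext}
(1-Cs^\epsilon)\,u\le\tu\le u,\qquad H_e\tu\le C\,\tu\,\min\{s^{-2},s^{-1-\theta}\}.
\end{equation}
The same estimates hold for $v$ and $\tv$.
\end{Prop}

\begin{proof}
For a null vector $W\ne0$, the function $|\ip\cdot W|^{-2\alpha}$ is plurisubharmonic and is annihilated by $\Box$. So $\tu_0=\mathcal Ev^p$ and $\tv_0=\mathcal Eu^q$ belong to $\cS_\alpha$. Define $\tu_{j+1}=G\tv_j^p$ and $\tv_{j+1}=G\tu_j^q$. By Lemmas \ref{power} and \ref{commute} and induction, these functions belong to $\cS_\alpha$, increase with $j$, and satisfy $\tu_0\le\tu_j\le u$ and $\tv_0\le\tv_j\le v$. Their limits $\tu,\tv$ belong to $\cS_\alpha$ and solve the two equations, by monotone convergence.

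Fix $0<\epsilon<\min\{1,\gamma\}$. If $\re w\ge0$, then $0\le|w|^{-2\alpha}-|w+s|^{-2\alpha}\le Cs^\epsilon|w|^{-2\alpha-\epsilon}$. By \eqref{pairing} and Lemma \ref{harnack},
$$u(\xi)-\tu_0(\xi,s)\le Cs^\epsilon\Big(u(\xi)+\sup_{B(\xi,1)}v^p\Big)\le Cs^\epsilon u(\xi).$$
This is the first estimate. For fixed $\xi$, let $\varphi=-s\,\partial_s\log\tu\ge0$. By Lemma \ref{pointwise} and scaling, $\varphi$ is uniformly bounded in $C^{1/2}$ as a function of $\log s$. Hence, for small $s$,
$$c\,\varphi(s)^3\le\int_0^s\varphi(s')\,\frac{ds'}{s'}=\log\frac u{\tu}\le Cs^\epsilon .$$
Thus $\varphi\le C\min\{1,s^{\epsilon/3}\}$, and \eqref{He} gives the second estimate with $\theta=1-\epsilon/3$.
\end{proof}

\section{Maximum principle and Pohozaev identity}

Until the end of the proof of Proposition \ref{bubble}, $u,v,\tu,\tv$ are as in Proposition \ref{extension}. Lemma \ref{commute} applies to $\tv^p$ and $\tu^q$. So $H_a\tu$ and $H_a\tv$ are continuous, and
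\begin{equation}\label{lin}
D_\kappa\tu=G'D_\kappa\tv^p,\quad D_\kappa\tv=G'D_\kappa\tu^q,\quad c_0\cM_r\tv^p\le\tu,\quad c_0\cM_r\tu^q\le\tv .
\end{equation}
We measure the strength of the nonlinear terms by
$$m_1=s^\gamma\,\tv^p/\tu,\qquad m_2=s^\gamma\,\tu^q/\tv .$$
Both are at most $1$, since $\cM_0S\le GS$. Our maximum principle says that the sign of $D_\kappa\tu$ only has to be checked where neither of them is small.

\begin{Lem}\label{MP}
There is $\epsilon_1>0$ with the following property. If $\kappa\ge0$ and $D_\kappa\tu\ge0$ on $\Sigma=\{\min\{m_1,m_2\}\ge\epsilon_1\}$, then $D_\kappa\tu\ge0$ and $D_\kappa\tv\ge0$ everywhere.
\end{Lem}

\begin{proof}
All constants below are independent of $\kappa$. Let
$$E_1=s^{1+\theta}(-D_\kappa\tu)_+/\tu,\qquad E_2=s^{1+\theta}(-D_\kappa\tv)_+/\tv,$$
regarded as functions of degree zero. They are bounded by \eqref{ext}; we denote the supremum by $\|\cdot\|$. By \eqref{key} and \eqref{lin}, $-D_\kappa\tu\le pp_*\,G'(\tv^ps^{-1-\theta}E_2)$.

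Let $Z=Z(\xi,s)$. The point $W=Z+\sqrt{rs}\,\omega$ satisfies $\ip WW=s(1-r)$ and $|W_0|\le2$. Its height $\ip WW/|W_0|^2$ in the half-space is therefore at least $s(1-r)/4$. It follows that
$$E_1(Z)\le\frac C{\tu(Z)}\int_{[0,1)}\cM_r(\tv^pE_2)(Z)\,\frac{d\mu(r)}{(1-r)^\theta}.$$
Since $\theta<1$, the quantity $\chi(r_0)=\int_{(r_0,1)}(1-r)^{-\theta}d\mu$ is finite for $r_0=0$ and tends to zero as $r_0\uparrow1$. We always have $\cM_r\tv^p\le\tu/c_0$. For $r\le r_0$, the Harnack inequality also gives $\cM_r\tv^p\le C(r_0)\,m_1\tu$. Let $N$ be the set of points $W$ with $r\le r_0$. Then
\begin{equation}\label{split}
E_1(Z)\le C\chi(r_0)\|E_2\|+\min\{C,\,C(r_0)m_1(Z)\}\,\sup_NE_2,
\end{equation}
and the same holds with the indices exchanged. Hence $\|E_2\|\le C\|E_1\|$, and
$$E_i\le\varpi(m_i)\|E_1\|\quad(i=1,2),\qquad\varpi(m)=C\inf_{r_0}\big(\chi(r_0)+C(r_0)m\big).$$
The function $\varpi$ is nondecreasing and $\varpi(0^+)=0$. By the Harnack inequality, $m_2\le C(r_0)m_2(Z)$ on $N$. Using \eqref{split} again, we obtain
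$$E_1(Z)\le C\big[\chi(r_0)+\varpi\big(C(r_0)m_2(Z)\big)\big]\|E_1\| .$$
Choose $r_0$ close to $1$ and then $\epsilon_1$ small. Then $E_1(Z)\le\frac12\|E_1\|$ if either $m_1(Z)<\epsilon_1$ or $m_2(Z)<\epsilon_1$. Since $E_1=0$ on $\Sigma$, we conclude that $\|E_1\|=0$, and then $\|E_2\|=0$.
\end{proof}

\begin{Lem}\label{means}
If $S\in\cS_\beta$ and $\Box S=0$, then $\cM_1S\equiv\infty$.
\end{Lem}

\begin{proof}
By invariance we may work at $e_0$. By \eqref{boxball}, $S$ is smooth and $M(r)=\cM_rS(e_0)$ solves
$$r(1-r)M''+\big(n+1-(2\beta+1)r\big)M'-\beta^2M=0 .$$
So $M=S(e_0)\,{}_2F_1(\beta,\beta;n+1;r)$, which is unbounded because $2\beta>n+1$.
\end{proof}

\begin{Prop}\label{bubble}
Let $(u,v)$ be a bounded positive solution of \eqref{P} with $p,q\le p_*$. Then $p=q=p_*$. Moreover, a sequence of left translates of $(u,v)$ converges locally uniformly to a pair $(\hat u,\hat v)$ with
\begin{equation}\label{decay}
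0<\hat u(\xi),\ \hat v(\xi)\le C(1+|\xi|)^{2\gamma-Q}.
\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1. On $\Sigma$ we have $s\ge c$ and $\Box\tu\ge c\,\tu/s$.} By \eqref{ext} and Lemma \ref{harnack}, $m_1\le Cs^\gamma$ for small $s$. This proves the first bound. If the second fails, there are $Z_j=Z(\xi_j,s_j)\in\Sigma$ with $s_j\Box\tu(Z_j)/\tu(Z_j)\to0$. The functions
$$S_j(\xi,s)=s_j^\gamma\,\tv^p(\xi_j\circ\delta_{\sqrt{s_j}}\xi,\,s_js)\big/\tu(Z_j)$$
belong to $\cS_\beta$. At $e_0$ they satisfy $\epsilon_1\le S_j\le1$, $\cM_rS_j\le1/c_0$ and $G'\Box S_j\to0$. By the lower bound for the kernel in \eqref{kernel}, $\Box S_j\to0$ in $L^1_{\rm loc}$. The limit of a subsequence contradicts Lemma \ref{means}.

\emph{Step 2. The extremal quotient.} By Step 1 and \eqref{ext}, $H_e\tu/\Box\tu\le C/s\le C$ on $\Sigma$. Let $\kappa$ be the supremum of this quotient on $\Sigma$, with $\kappa=0$ if $\Sigma$ is empty. By Lemma \ref{MP} and \eqref{key}, the four functions $D_\kappa\tu$, $D_\kappa\tv$, $D_\kappa\tu^q$ and $D_\kappa\tv^p$ are nonnegative. If $\kappa=0$, then $H_e\tu\equiv0$. By \eqref{chain}, $\ip e\zeta\equiv0$, so $\tu$ and $u$ are constant, which is impossible. Thus $\kappa>0$.

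Choose $Z_j=Z(\xi_j,s_j)\in\Sigma$ along which the quotient tends to $\kappa$. Then $c\le s_j\le C$. On $\Sigma$ we have $\epsilon_1\tu\le s^\gamma\tv^p$ and $\epsilon_1\tv\le s^\gamma\tu^q$. Since $pq>1$, the bounded sequences $\tu(Z_j)$ and $\tv(Z_j)$ stay away from zero. Along a subsequence, $\tu(\xi_j\circ\xi,s)$ and $\tv(\xi_j\circ\xi,s)$ therefore converge locally uniformly to functions $\hat u,\hat v\in\cS_\alpha$, with $D_\kappa\hat u\ge0$ and $D_\kappa\hat v\ge0$.

\emph{Step 3. The case of equality.} Since $\Box\tu\le\alpha^2\tu/s$, we have $D_\kappa\tu(Z_j)\to0$. By \eqref{lin} and the lower bound for the kernel, $D_\kappa\hat v^p=0$. Apply \eqref{key} to $F=\hat v$. All the terms on its right-hand side are nonnegative, so
\begin{equation}\label{equality}
D_\kappa\hat v=0,\qquad\tau=0,\qquad(p_*-p)g=0 .
\end{equation}
In particular, the translates of the nonnegative function $D_\kappa\tv$ tend to zero in $L^1_{\rm loc}$. The second equation in \eqref{lin} now gives $D_\kappa\hat u^q=0$. Hence \eqref{equality} also holds for $\hat u$, with $q$ in place of $p$.

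The function $\hat v$ is not constant on the half-space. Otherwise $\hat v^p=C|Z_0|^{-2\beta}$ would be annihilated by $\Box$, while $c_0\cM_r\hat v^p\le\hat u$, against Lemma \ref{means}. So $g\not\equiv0$ and $p=p_*$. In the same way $q=p_*$.

Since $\tau=0$, $\log\hat v$ is pluriharmonic and its vector $\zeta$ is antiholomorphic. The equation $D_\kappa\hat v=0$ reads $|\zeta_0|^2=\kappa\ip\zeta\zeta$, and $\zeta_0=\ip\zeta e\not\equiv0$. On a connected open set where $\zeta_0\ne0$, write $\zeta/\zeta_0=(1,z_*,w_*)=Z_*$. Then $\re w_*-|z_*|^2=1/\kappa$, so $|z_*|^2$ is pluriharmonic. It follows that $z_*$ is constant, and then so is $w_*$. From $\ip Z\zeta=\alpha$ we get $\partial_a\log\hat v=-\alpha\ip a{Z_*}/\ip Z{Z_*}$. By analyticity, $\hat v=C|\ip Z{Z_*}|^{-2\alpha}$ everywhere, with $Z_*\in\mathcal C$.

The same applies to $\hat u$. The traces of these two functions at $s=0$ satisfy \eqref{decay}. By the first estimate in \eqref{ext}, they are the locally uniform limits of $u(\xi_j\circ\xi)$ and $v(\xi_j\circ\xi)$.
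\end{proof}

We now return to general kernels. To a solution of \eqref{I} we associate the interaction measure
$$d\pi(\xi,\eta)=k(\eta^{-1}\circ\xi)\,u^q(\xi)\,v^p(\eta)\,d\xi\,d\eta .$$
Its marginals are $u^{q+1}d\xi$ and $v^{p+1}d\eta$.

\begin{Lem}\label{pohozaev}
There are $\vartheta\in(0,\frac14)$ and $c,C>0$, uniform along convergent data, such that for every solution and every $R>0$, with $I=B_{\vartheta R}$ and $O=\CH\setminus B_{R/2}$,
\begin{multline}\label{poh}
\Big(\frac Q{p+1}+\frac Q{q+1}-\nu\Big)\pi(I\times I)+c\,\pi(I\times O)+c\,\pi(O\times I)\\
\le C\int_{B_{R/2}\setminus B_{\vartheta R}}\big(u^{q+1}+v^{p+1}\big).
\end{multline}
\end{Lem}

\begin{proof}
Fix $\psi\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, and put $h(\xi)=2t\,\psi(\delta_{1/R}\xi)$. Its second horizontal derivatives are bounded independently of $R$. Consider the contact vector field (see \cite{KR})
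$$\Xi=h\,\partial_t+\frac14\sum_j\big((X_jh)Y_j-(Y_jh)X_j\big).$$
It is supported in $B_{R/2}$, it generates the dilations in $B_{R/4}$, and $\dv\Xi=(n+1)\partial_th$ is bounded.

Move both $\xi$ and $\eta$ along the flow of $\Xi$, and write $\eta^{-1}\circ\xi=(\hat z,\hat t)$ and $d=d(\xi,\eta)$. The velocity of $\hat z$ is $O(d)$. A direct computation shows that the velocity of $\hat t$ is
$$h(\xi)-h(\eta)-\tfrac12\,\hat z\cdot\big(\nabla_\bH h(\xi)+\nabla_\bH h(\eta)\big),$$
with the scalar product of $\R^{2n}$. This is $O(d^2)$, by integration along a horizontal curve of length $O(d)$. So the derivative $J_0(\xi,\eta)$ of $\log k(\eta^{-1}\circ\xi)$ along the flow is bounded.

For $f_1,f_2\in C_c^\infty(\CH)$, transport the measures $f_1\,d\xi$ and $f_2\,d\eta$ by the flow, and differentiate the integral of $k(\eta^{-1}\circ\xi)$ against their product. We obtain
$$\int f_1\,\Xi Kf_2+\int f_2\,\Xi Kf_1=\iint J_0\,k(\eta^{-1}\circ\xi)f_1(\xi)f_2(\eta)\,d\xi\,d\eta .$$
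If one of $f_1,f_2$ vanishes on $B_R$, the same formula follows by differentiating under the integral sign, without compactness of the supports. Hence it holds for $f_1=u^q$ and $f_2=v^p$. Integrating by parts on the left, we find
$$\iint J\,d\pi=0,\qquad J=J_0+\frac{\dv\Xi(\xi)}{q+1}+\frac{\dv\Xi(\eta)}{p+1}.$$
The function $J$ is bounded and vanishes on $O\times O$. On $I\times I$ it equals $\frac Q{p+1}+\frac Q{q+1}-\nu$. On $I\times O$ the velocities of $\hat z$ and $\hat t$ are bounded by $C\vartheta d$ and $C\vartheta d^2$, so $J\ge\frac Q{q+1}-C\vartheta$. Similarly $J\ge\frac Q{p+1}-C\vartheta$ on $O\times I$. All the remaining pairs have a point in $B_{R/2}\setminus B_{\vartheta R}$. For small $\vartheta$ this gives \eqref{poh}.
\end{proof}

\begin{Prop}\label{gap}
Let $(u_j,v_j)$ be solutions of \eqref{I} with $u_j,v_j\le1$, for data converging to $(|\xi|^{2\gamma-Q},p_*,p_*)$. Suppose that $(u_j,v_j)$ converges locally uniformly to a pair satisfying \eqref{decay}. Then, for large $j$,
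$$\frac1{p_j+1}+\frac1{q_j+1}\le\frac{\nu_j}Q .$$
\end{Prop}

\begin{proof}
Suppose not. Along a subsequence, the first coefficient in \eqref{poh} is then positive. Put $\nu_*=Q-2\gamma$. Since $\nu_*(p_*+1)=2Q$, we can fix $\varsigma<\nu_*$ and $1<\bar p<p_*$ such that
\begin{equation}\label{choice}
\varsigma(\bar p+1)>Q+\nu_*,\qquad\mbox{and hence}\qquad\varsigma\bar p>Q .
\end{equation}
We take $j$ large and drop it from the notation; constants do not depend on it. Let $w=u+v$ and $f=u^q+v^p$, so that $w=Kf$ and $f\le2w^{\bar p}$. Put $\Lambda=2\sup(1+|\xi|)^\varsigma(\hat u+\hat v)$, and let $R\le\infty$ be the largest radius such that
$$w(\xi)\le\Lambda(1+|\xi|)^{-\varsigma}\qquad\mbox{in }B_R .$$
By local uniform convergence, $R\to\infty$ as $j\to\infty$. For a finite radius $R'\le R$, the right-hand side of \eqref{poh} is at most $C(R')^{Q-\varsigma(\bar p+1)}$. If $R=\infty$, letting $R'\to\infty$ gives $\pi=0$, which is absurd. So $R<\infty$, and there is $\xi_*\in\partial B_R$ with $w(\xi_*)=\Lambda(1+R)^{-\varsigma}$. Since $u,v\ge c$ on $B_1$, \eqref{poh} yields
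\begin{equation}\label{upper}
A:=\int_{|\eta|\ge R/2}f(\eta)\,|\eta|^{-\nu}\,d\eta\le CR^{Q-\varsigma(\bar p+1)}.
\end{equation}
We claim that $A\ge cR^{-\nu}$. For large $j$ this contradicts \eqref{upper} and \eqref{choice}, and ends the proof.

Let $\Omega=B(\xi_*,R/4)$, and let $\epsilon_2>0$ be a small constant to be chosen. If $\int_\Omega f\ge\epsilon_2$, the claim is clear. Suppose that $\int_\Omega f<\epsilon_2$. We have $f\le\Theta w$, where $\Theta=u^{q-1}+v^{p-1}\le2$. Fix $m$ with $\frac{p_*}{p_*-1}<m<\frac Q{2\gamma}$, which is possible because $2\gamma<Q$. For large $j$ we have $\Theta^m\le Cf$. Splitting the integral at distance $\ell$ and using H\"older's inequality, we get
$$K(\Theta\mathbf 1_\Omega)\le C\ell^{Q-\nu}+C\ell^{Q-\nu-Q/m}\epsilon_2^{1/m}\le2^{-Q-1},$$
if first $\ell$ and then $\epsilon_2$ are chosen small.

Let $\Omega_i$ be the closed ball of center $\xi_*$ and radius $(1-2^{-i})R/4$, for $i\ge0$. If $\xi\in\Omega_i$ and $\eta\notin\Omega_{i+1}$, then $d(\xi,\eta)\ge c\,2^{-i}(R+|\eta|)$. Moreover $\int_{B_{R/2}}f\le C$, because $\varsigma\bar p>Q$. Therefore
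$$\sup_{\Omega_i}w\le2^{-Q-1}\sup_{\Omega_{i+1}}w+C\,2^{iQ}(R^{-\nu}+A).$$
Since $w$ is bounded, iteration gives $\Lambda(1+R)^{-\varsigma}=w(\xi_*)\le C(R^{-\nu}+A)$. As $\varsigma<\nu_*$ and $R\to\infty$, we obtain $A\ge cR^{-\varsigma}\ge cR^{-\nu}$, as claimed.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{main2} and \ref{main3}}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main3}]
The first theorem is a special case of the second. Suppose that Theorem \ref{main3} fails for $\varepsilon_0=1/j$, for every $j$. We obtain data $(k_j,p_j,q_j)$ with
$$\frac1{p_j+1}+\frac1{q_j+1}>\frac{\nu_j}Q$$
which admit solutions. Along a subsequence these data converge to $(|\xi|^{2\gamma-Q},p,q)$, with $p,q\le p_*$. By Lemma \ref{mass}, $pq>1$. By Lemma \ref{compact}, we can choose solutions with $u_j,v_j\le1$ which converge locally uniformly, along a further subsequence, to a bounded solution $(u,v)$ for the limit data.

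By Proposition \ref{bubble}, $p=q=p_*$, and there are points $\xi_i$ such that $(u,v)(\xi_i\circ\xi)$ converges to a pair satisfying \eqref{decay}. Choose $j_i\uparrow\infty$ so that $|u_{j_i}-u|+|v_{j_i}-v|\le1/i$ on $B(\xi_i,i)$. The solutions $(u_{j_i},v_{j_i})(\xi_i\circ\xi)$ converge locally uniformly to the same pair. This contradicts Proposition \ref{gap}.
\end{proof}

To pass to the local problems we need a representation formula. We use three facts on the sub-Laplacian of a Carnot group (see \cite{BLU}): it is hypoelliptic; a continuous distributional supersolution which attains its global minimum is constant; and a nonnegative entire harmonic function is constant. They apply to $\mathcal L$ on $\CH\times\R$, because $\mathcal L$ is the step two sub-Laplacian $\Delta_\bH+\partial_\lambda^2+(\partial_{\lambda'}+2\lambda\partial_t)^2$ acting on functions independent of $\lambda'$.

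\begin{Lem}\label{repr}
Let $U\in C^2(\CH\times\R^+)\cap C^1(\overline{\CH\times\R^+})$ be nonnegative, with $\mathcal LU=0$ and $-\partial_\lambda U=f\ge0$ on $\{\lambda=0\}$. Put $\Psi(\xi,\lambda)=((|z|^2+\lambda^2)^2+t^2)^{-\frac{Q-1}4}$. Then, for some constants $c'\ge0$ and $c_n>0$,
$$U(\xi,\lambda)=c'+c_n\int_{\CH}\Psi(\eta^{-1}\circ\xi,\lambda)f(\eta)\,d\eta .$$
\end{Lem}

\begin{proof}
Extend $U$ evenly in $\lambda$. Then $-\mathcal LU$ is the measure $2f\,d\xi$ carried by $\{\lambda=0\}$. By Lemma 2.1 in \cite{CT}, $\mathcal L\Psi=0$ away from the origin. By homogeneity, $-\mathcal L\Psi$ is a multiple $2/c_n$ of the Dirac mass. The multiple is positive, as one sees by testing with a decreasing cutoff function of $(|z|^2+\lambda^2)^2+t^2$.

Take continuous compactly supported functions $0\le f_j\uparrow f$, and let $U_j$ be the corresponding integral terms. They are continuous and vanish at infinity. The supersolution $U-U_j$ cannot have a negative minimum, so $U_j\le U$. Hence the integral term $U_\infty$ corresponding to $f$ is finite, and therefore continuous. The difference $U-U_\infty$ is nonnegative and $\mathcal L$-harmonic, so it is constant.
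\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(i) Let $u,v$ be the traces of $U,V$. By Lemma \ref{repr}, $u=c'+Kv^p$ and $v=c''+Ku^q$, with $k=c_n|\xi|^{1-Q}$ and $c',c''\ge0$. Since $K1=\infty$, both constants vanish. So either $u\equiv v\equiv0$, or $(u,v)$ is a positive solution. Theorem \ref{main} excludes the second case, and Lemma \ref{repr} then gives $U\equiv V\equiv0$.

(ii) The proof of Lemma \ref{repr} applies to $\Delta_\bH$, whose fundamental solution is a positive multiple of $|\xi|^{2-Q}$. We conclude as in (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} I. Birindelli, J. Prajapat, \emph{Nonlinear Liouville theorems in the Heisenberg group via the moving plane method}, Comm. Partial Differential Equations 24 (1999).

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

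\bibitem{BFM} T. Branson, L. Fontana, C. Morpurgo, \emph{Moser--Trudinger and Beckner--Onofri's inequalities on the CR sphere}, Ann. of Math. 177 (2013).

\bibitem{CT} E. Cinti, J. Tan, \emph{A nonlinear Liouville theorem for fractional equations in the Heisenberg group}, J. Math. Anal. Appl. 433 (2016); arXiv:1504.03122.

\bibitem{dFF} D. G. de Figueiredo, P. Felmer, \emph{A Liouville-type theorem for elliptic systems}, Ann. Scuola Norm. Sup. Pisa 21 (1994).

\bibitem{FF} F. Ferrari, B. Franchi, \emph{Harnack inequality for fractional sub-Laplacians in Carnot groups}, Math. Z. 279 (2015).

\bibitem{Fo} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975).

\bibitem{FGMT} R. L. Frank, M. d. M. Gonz\'alez, D. D. Monticelli, J. Tan, \emph{An extension problem for the CR fractional Laplacian}, Adv. Math. 270 (2015).

\bibitem{FL} R. L. Frank, E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012).

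\bibitem{GS} B. Gidas, J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{Han} X. Han, \emph{Existence of maximizers for Hardy--Littlewood--Sobolev inequalities on the Heisenberg group}, Indiana Univ. Math. J. 62 (2013).

\bibitem{JL} D. Jerison, J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988).

\bibitem{JLX} T. Jin, Y. Y. Li, J. Xiong, \emph{The Nirenberg problem and its generalizations: a unified approach}, Math. Ann. 369 (2017).

\bibitem{KR} A. Kor\'anyi, H. M. Reimann, \emph{Foundations for the theory of quasiconformal mappings on the Heisenberg group}, Adv. Math. 111 (1995).

\bibitem{KRZ} V. Kumar, M. Ruzhansky, R. Zhang, \emph{Liouville type theorems for subelliptic systems on the Heisenberg group with general nonlinearity}.

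\bibitem{Li} J. Li, \emph{Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group}, arXiv:2608.10642.

\bibitem{LLZ} K. Li, H. Lu, Z. Zhang, \emph{The fractional H\'enon--Lane--Emden conjecture and some critical nonexistence phenomena}, arXiv:2610.22802.

\bibitem{LZ} Y. Liao, N. Zhou, \emph{Global classification and asymptotics for the CR Yamabe equation with an isolated singularity}, arXiv:2612.26787.

\bibitem{MO} X.-N. Ma, Q. Ou, \emph{A Liouville theorem for a class semilinear elliptic equations on the Heisenberg group}, Adv. Math. 413 (2023).

\bibitem{OAI} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint, September 2026.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).

\bibitem{PV} J. Prajapat, A. S. Varghese, \emph{Symmetry and classification of solutions to an integral equation in the Heisenberg group $\mathbb H^n$}.

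\bibitem{WZ} J. Wang, S. Zhang, \emph{A Liouville theorem for the Lane--Emden system on the Heisenberg group}, arXiv:2612.34515.

\bibitem{XY} M. Xu, H. Yang, \emph{Isolated singularities of the CR Yamabe equation on the Heisenberg group II}, arXiv:2612.32904.

\bibitem{ZCWZ} S. Zhang, J. Chen, J. Wang, T. Zhong, \emph{A Liouville theorem for the Lane--Emden system on the high dimension Heisenberg group}, arXiv:2612.48592.

\bibitem{Hopf} \emph{A Liouville theorem for the Lane--Emden system on the Heisenberg group under Hopf circle symmetry}, arXiv:2612.42571.

\end{thebibliography}

\end{document}
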